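# Line tension and strain-gradient plasticity from arbitrary dislocation networks in three dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive strain-gradient plasticity as the Γ-limit of the elastic energy of dislocation lines in three dimensions, for both linear and frame-indifferent nonlinear elasticity. The lines may form any rectifiable network, with no assumption on separation, curvature or slip planes. The same proof removes the diluteness hypothesis from the three-dimensional line-tension limit. The main tool is a structure theorem: every configuration is close to a network whose line energy is bounded, with the sharp constant, by the elastic energy.

## 1. Introduction and results

Garroni, Leoni and Ponsiglione [GLP] derived strain-gradient plasticity from the elastic energy of about $|\log\varepsilon|$ dislocations, where $\varepsilon$ is the lattice spacing. Their dislocations are straight, parallel and well separated. Real dislocations are curved, and form junctions and tangles.

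The best previous results known to me are the following.

* **Two dimensions.** In linear elasticity with a core energy, separation was removed by De Luca, Garroni and Ponsiglione [DGP] for boundedly many dislocations, and by Ginster [Gi] in the regime of [GLP]. For separated dislocations, [MSZ] treats nonlinear elasticity and [FPP] treats linearized polycrystals.
* **One slip plane.** Conti, Garroni and Müller derived line tension [CGM1] and strain-gradient plasticity [CGM2] without separation.
* **Three dimensions.** The line-tension limit is known for *dilute* networks [CGO1, GMS, CGMar, CGO2]. Conti, Garroni and Marziani [CGMar, §1] explain why the slicing method of Ginzburg–Landau theory does not apply directly, and remark that removing diluteness "may be very difficult". Fortuna and Garroni [FG] homogenized the line-tension functional itself. They announce a derivation of plasticity from elasticity, which to my knowledge has not appeared.

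We prove compactness and Γ-convergence in three dimensions, with no geometric restriction on the networks, in the line-tension, dilute, strain-gradient and polycrystal scalings.

### 1.1 The models

Let $\Omega\subset\mathbb R^3$ be bounded, open and star-shaped with respect to a ball centred at $0$. Let $\mathcal B\subset\mathbb R^3$ be a lattice of full rank, normalized so that $|b|\ge1$ for $b\in\mathcal B\setminus\{0\}$.

A *network* is a finite, row-wise divergence-free measure $\mu=b\otimes t\,\mathcal H^1\llcorner\gamma$ on $\Omega$. Here $\gamma$ is rectifiable with unit tangent $t$, and $b:\gamma\to\mathcal B$. For a network $\mu$ and $\beta\in L^1(\Omega;\mathbb R^{3\times3})$, set

$$E_\varepsilon(\mu,\beta)=\frac1{\varepsilon^2}\int_\Omega W(\beta)\,dx+\kappa|\mu|(\Omega)\qquad\text{if }\operatorname{curl}\beta=\varepsilon\,\mu*\eta_\varepsilon,$$

and $E_\varepsilon=\infty$ otherwise. Write $d(F)=\operatorname{dist}(F,SO(3))$. We treat three models.

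**(A) Nonlinear, with no regularization and no core energy.** Here $\eta_\varepsilon=\delta_0$ and $\kappa=0$. The density $W$ is continuous, is $C^2$ near $I$, satisfies $W(RF)=W(F)$ for $R\in SO(3)$, and for some $1<p<2$ obeys
$$c\min(d^2,d^p)\le W\le C\min(d^2,d^p).$$

**(B) Nonlinear, with quadratic growth.** Here $W$ is as in (A) with $p=2$, the kernel $\eta_\varepsilon$ is a standard mollifier supported in $B_\varepsilon$, and $\kappa>0$ is fixed. The curl constraint is imposed at distance greater than $\varepsilon$ from $\partial\Omega$.

**(C) Linear.** This is as (B), with $W(F)=W_0(F-I)$.

In all cases $W_0(A)=\frac12\mathbb CA:A$, with $\mathbb C=D^2W(I)$, depends only on $\operatorname{sym}A$ and is positive definite on symmetric matrices. The core term in (B) and (C) is the analogue of that in [DGP, Gi]. It penalizes oscillations below the mollification scale and does not appear in the limit.

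### 1.2 The limit energy

Let $\beta_{b,t}$ be the $t$-invariant, $(-1)$-homogeneous strain of a straight dislocation:
$$\operatorname{curl}\beta_{b,t}=b\otimes t\,\mathcal H^1\llcorner\mathbb Rt,\qquad \operatorname{div}\mathbb C\beta_{b,t}=0.$$
Its prelogarithmic energy is $\psi(b,t)=\int_{S^2\cap t^\perp}W_0(\beta_{b,t})\,d\mathcal H^1$. For $R\in SO(3)$ and $\nu=b\otimes t\,\mathcal H^1\llcorner\gamma$, let
$$\Psi_R(\nu,U)=\int_{\gamma\cap U}\psi(R^Tb,t)\,d\mathcal H^1 .$$
Let $\Psi_R^{\rm rel}$ be its weak\* lower semicontinuous envelope on networks. The analogue of the plastic energy density of [GLP] is
$$g_R(A)=\inf\Big\{\sum_k\lambda_k\psi(R^Tb_k,t_k):\ A=\sum_k\lambda_k\,b_k\otimes t_k,\ \lambda_k\ge0,\ b_k\in\mathcal B,\ t_k\in S^2\Big\},$$
where the sums are finite. It is convex, positively 1-homogeneous and comparable to $|A|$. Put $\mathcal G_R(\mu,U)=\int_Ug_R(d\mu/d|\mu|)\,d|\mu|$. We omit $U$ when it is the whole domain, and $R$ when $R=I$.

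Let $\Lambda=|\log\varepsilon|$. Let $N=N_\varepsilon\ge1$, the order of the total dislocation length, satisfy
$$\log N=o(\Lambda/\log\Lambda).\tag{1}$$
Put $a=\sqrt{N\Lambda}$ and $\bar a=\max(a,N)$. The strain is $S(F)=\sqrt{F^TF}-I$ in (A) and (B), and $S(F)=\operatorname{sym}F-I$ in (C).

We write $(\mu_\varepsilon,\beta_\varepsilon)\to(R,\mu,e,\xi)$ if there are rotations $R_\varepsilon\to R$ such that, in $\mathcal D'(\Omega)$,
$$\frac{\mu_\varepsilon}N\to\mu,\qquad \frac{S(\beta_\varepsilon)}{\varepsilon a}\to e,\qquad \frac{R_\varepsilon^T\beta_\varepsilon-I}{\varepsilon\bar a}\to\xi.\tag{2}$$
In (C) we take $R_\varepsilon=R=I$ and read $R_\varepsilon^T\beta_\varepsilon$ as $\beta_\varepsilon$ minus a constant skew matrix.

A *state* is a quadruple $(R,\mu,e,\xi)$ in which $\mu$ is a finite divergence-free measure, $e\in L^2(\Omega)$ is symmetric, $\xi\in L^{3/2}(\Omega)$, and the constraints in the table hold. Set $F=\infty$ on all other quadruples.

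| Regime | Constraints | Limit energy $F$ |
|---|---|---|
| $N=1$ | $\mu$ is a network, $\operatorname{sym}\xi=e$, $\operatorname{curl}\xi=0$ | $\int_\Omega W_0(e)+\Psi_R^{\rm rel}(\mu)$ |
| $1\ll N\ll\Lambda$ | $\operatorname{sym}\xi=e$, $\operatorname{curl}\xi=0$ | $\int_\Omega W_0(e)+\mathcal G_R(\mu)$ |
| $N=\Lambda$ | $\operatorname{sym}\xi=e$, $\operatorname{curl}\xi=R^T\mu$ | $\int_\Omega W_0(e)+\mathcal G_R(\mu)$ |
| $N\gg\Lambda$ | $\operatorname{sym}\xi=0$, $\operatorname{curl}\xi=R^T\mu$ | $\int_\Omega W_0(e)+\mathcal G_R(\mu)$ |

### 1.3 The new results

**Theorem 1.** *In each of the three models and four regimes, the following hold as $\varepsilon\to0$.*

1. *Every sequence with $E_\varepsilon(\mu_\varepsilon,\beta_\varepsilon)\le C_0N\Lambda$ has a subsequence converging to a state.*
2. *If $(\mu_\varepsilon,\beta_\varepsilon)\to(R,\mu,e,\xi)$, then $\liminf E_\varepsilon(\mu_\varepsilon,\beta_\varepsilon)/(N\Lambda)\ge F(R,\mu,e,\xi)$.*
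3. *Every state is the limit of a sequence along which $E_\varepsilon/(N\Lambda)\to F$.*

For $N=\Lambda$ and $R=I$, the limit is the strain-gradient energy $\int W_0(\xi)+g(\operatorname{curl}\xi)$. For $N=1$ it is the line-tension limit without diluteness.

In the last regime, $\xi$ is a $BV$ field of infinitesimal rotations. Put $\vartheta=\varepsilon N$. A wall with normal $n$ and misorientation $\vartheta A$ has, to leading order, unscaled energy $\varepsilon\vartheta|\log\vartheta|\,g(n\times A)$ per unit area, with the cross product taken row-wise. This is the Read–Shockley law with its sharp constant in the range (1). Angles independent of $\varepsilon$, as in [LL], are not covered.

**Theorem 2 (structure theorem).** *Assume (1) and $E_\varepsilon(\mu_\varepsilon,\beta_\varepsilon)\le C_0N\Lambda$. Let $U\Subset\Omega$ be open and let $\delta>0$ be small. For small $\varepsilon$ there are rotations $R_\varepsilon$, networks $\nu_\varepsilon$, and finite sums $\nu^0_\varepsilon$ of non-overlapping segments with Burgers vectors in $\mathcal B$, such that*
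$$\frac{\mu_\varepsilon-\nu_\varepsilon}N\to0\ \text{ in }\mathcal D'(\Omega),\qquad |\nu_\varepsilon-\nu_\varepsilon^0|(U)\le C\delta N,\qquad \Lambda\,\Psi_{R_\varepsilon}(\nu^0_\varepsilon)\le(1+C\delta)E_\varepsilon(\mu_\varepsilon,\beta_\varepsilon).$$
*The constant $C$ does not depend on $U$ or $\delta$.*

**Method.** At each scale we replace the network by a nearly shortest approximation. Its length is monotone in the scale, so it is almost constant on most long ranges of scales. A pigeonhole argument of this kind is used for one slip plane in [CGM1].

On such a range the approximation is almost length minimizing. The monotonicity formula then shows that it is close to a single straight line at most points and scales. A Littlewood–Paley decomposition assigns elastic energy to each scale, and duality gives the sharp lower bound there. The recovery sequences are Poisson clouds of dislocations.

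## 2. Standard tools

Balls are closed. We write $\mathbf M(T)$ for the total mass of a measure and $\langle\partial T,u\rangle=\langle T,\nabla u\rangle$. The oriented segment from $x$ to $y$ with Burgers vector $b$ is $b[x,y]$.

A *cycle* is a compactly supported divergence-free measure on $\mathbb R^3$. A cycle annihilates constants. Hence, if it is supported in a ball of radius $\rho$,
$$|\langle T,\Phi\rangle|\le\rho\,\operatorname{Lip}(\Phi)\,\mathbf M(T).\tag{3}$$

**(T1) Currents** [Fe]. In a basis of $\mathcal B$, a network is a triple of closed integer rectifiable currents. The closure theorem therefore applies. If $A\Subset\Omega$ and $\partial(\nu\llcorner A)$ has finite mass, it is a finite sum $\sum b_k\delta_{x_k}$ with $x_k\in\partial A$, $b_k\in\mathcal B$ and $\sum b_k=0$. For Lipschitz $u$ and almost every $s$, in $\Omega$,
$$\partial(\nu\llcorner\{u\le s\})=\sum_{y\in\gamma\cap\{u=s\}}\pm b(y)\delta_y.$$
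Moreover, for Borel $h\ge0$,
$$\int\sum_{y\in\gamma\cap\{u=s\}}h(y)|b(y)|\,ds=\int h\,|\partial_tu|\,d|\nu| .$$

**(T2) Rigidity** [CG]. Let $V$ be a bounded connected Lipschitz set. For each $\beta$ there is $R\in SO(3)$ with
$$\|\beta-R\|_{L^{3/2}(V)}\le C\big(\|d(\beta)\|_{L^{3/2}(V)}+|\operatorname{curl}\beta|(V)\big).$$
The same holds with a skew matrix in place of $R$ and $\operatorname{sym}\beta$ in place of $d(\beta)$. The constants are invariant under dilation of $V$.

**(T3) Strain fields** [CGO1; CGMar, §2]. There is a kernel $\mathcal N$, smooth away from $0$ and $(-2)$-homogeneous, such that $\beta_\nu=\mathcal N*\nu$ solves $\operatorname{curl}\beta_\nu=\nu$ and $\operatorname{div}\mathbb C\beta_\nu=0$ for every cycle $\nu$. For a straight line this formula gives $\beta_{b,t}$. The function $\psi$ is continuous and quadratic in $b$, with $c|b|^2\le\psi(b,t)\le C|b|^2$.

**(T4) Relaxation** [CGMas, Theorem 3.1, Lemmas 2.3 and 3.2]. On bounded Lipschitz sets, $\Psi^{\rm rel}_R=\int\psi_R^{\rm rel}(b,t)\,d\mathcal H^1$. The density is subadditive in $b$ and is at most $\min(\psi(R^Tb,t),C|b|)$. Every network in our domain $\Omega$ extends to a rectifiable cycle with multiplicities in $\mathcal B$ and no mass on $\partial\Omega$.

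## 3. Reduction to a linear problem

Model (A) has no core energy. We first show that one comes for free after a small modification, using the projection trick of [HKL].

**Lemma 3.** *In model (A), let $\operatorname{curl}\beta=\varepsilon\mu$. There are a network $\mu'$, a field $\beta'$ with $\operatorname{curl}\beta'=\varepsilon\mu'$, and a set $D\subset\Omega$ such that $\beta'=\beta$ and $|\beta|\le2$ off $D$, and*
$$\int_D\big(1+|\beta|+|\beta'|^{3/2}\big)+\varepsilon^2|\mu'|(\Omega)\le C\int_\Omega W(\beta).$$

*Proof.* Let $v$ be one of the three rows of $\beta$, written in a basis of $\mathcal B$. By (T4), $\varepsilon^{-1}\operatorname{curl}v$ extends to an integral cycle, which bounds an integral 2-current. Since $\Omega$ is simply connected, $v$ is the absolutely continuous part of $Du$ for some $u\in SBV(\Omega)$ with jumps in $\varepsilon\mathbb Z$. Thus
$$w=\exp(2\pi iu/\varepsilon)\in W^{1,1}(\Omega;S^1),\qquad v=\frac\varepsilon{2\pi}\,w\wedge\nabla w.$$

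Lipschitz truncation [FJM, Proposition A.1] gives $\tilde w:\Omega\to\mathbb R^2$ with $|\nabla\tilde w|\le C/\varepsilon$, such that $D_v=\{\tilde w\ne w\}$ satisfies
$$|D_v|\le C\int_{\{|\beta|>2\}}|\beta|\le C\int_\Omega W(\beta).$$
The last step holds because rotations have norm $\sqrt3<2$.

For $z\in\mathbb R^2$ with $|z|<1/2$, let $\pi_z$ be the retraction onto $S^1$ along rays from $z$. Put $w_z=\pi_z\circ\tilde w$. Then $w_z=w$ off $D_v$. The bound $|\nabla\pi_z(y)|\le C/|y-z|$ and the coarea formula give
$$\int_{|z|<1/2}\Big(\int_{D_v}|\varepsilon\nabla w_z|^{3/2}+\varepsilon^2\mathcal H^1(\tilde w^{-1}(z))\Big)dz\le C|D_v|.$$

For almost every $z$, the map $w_z$ is Sobolev and $\frac1{2\pi}\operatorname{curl}(w_z\wedge\nabla w_z)$ is the oriented level set $\tilde w^{-1}(z)$ with multiplicity one. Indeed, integrating either against a test function $\phi(z)$ gives $\phi(\tilde w)\nabla\tilde w_1\times\nabla\tilde w_2$.

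Choose such a $z$ at which the integrand above is at most its mean, and replace $v$ by $\frac{\varepsilon}{2\pi}w_z\wedge\nabla w_z$. Do this for all three rows. Let $D$ be the union of the sets $D_v$ and $\{|\beta|>2\}$. ∎

Fix $\phi_0\in C_c^\infty(\frac12\Omega)$ with $\int\phi_0=1$.

**Lemma 4.** *Let $E_\varepsilon(\mu_\varepsilon,\beta_\varepsilon)\le C_0N\Lambda$. There are rotations $R_\varepsilon$, networks $\mu_\varepsilon'$, fields $\xi_\varepsilon$, symmetric fields $e_\varepsilon\in L^2(\mathbb R^3)$ vanishing off $\Omega$, and measures $\sigma_\varepsilon\ge|\mu'_\varepsilon|$ of mass at most $M:=CN\Lambda$, with these properties.*

*(a) $\operatorname{curl}\xi_\varepsilon=R_\varepsilon^T\mu_\varepsilon'*\eta_\varepsilon$ at distance greater than $\varepsilon$ from $\partial\Omega$, and $\int\phi_0\xi_\varepsilon$ is symmetric.*

*(b) $\int W_0(e_\varepsilon)\le(1+o(1))E_\varepsilon(\mu_\varepsilon,\beta_\varepsilon)$.*

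*(c) The following tend to zero in $\mathcal D'(\Omega)$:*
$$\mu_\varepsilon'-\mu_\varepsilon,\qquad e_\varepsilon-\frac{S(\beta_\varepsilon)}\varepsilon,\qquad \xi_\varepsilon-\frac{R_\varepsilon^T\beta_\varepsilon-I}\varepsilon,\qquad e_\varepsilon-\operatorname{sym}\xi_\varepsilon .$$

*(d) For $V\Subset\Omega$ there are $s_V,C_V>0$ as follows. If $x\in V$, $K\ge M$, and $\sigma_\varepsilon(B_r(x))\le Kr$ for all $r>0$, then*
$$\int_{B_s(x)}|e_\varepsilon-\operatorname{sym}\xi_\varepsilon|\le C_V\Big(\frac{\varepsilon\Lambda K^3}{s}\Big)^{1/2}s^2\qquad\text{for }\varepsilon\le s\le s_V .$$

*Proof.* We drop the index $\varepsilon$. In (C), let $\xi$ be $(\beta-I)/\varepsilon$ minus a suitable constant skew matrix, and take $e=\operatorname{sym}\xi$, $\mu'=\mu$ and $\sigma=|\mu|$.

In (A), take $\beta',\mu',D$ from Lemma 3. In (B), take $\beta'=\beta$, $\mu'=\mu$ and $D=\emptyset$. Define
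$$\sigma=\varepsilon^{-2}\big(W(\beta)+1_D(1+|\beta|+|\beta'|^{3/2})\big)dx+|\mu'|,\qquad e=\varepsilon^{-1}S(\beta)\,1_{\{d(\beta)\le1/\Lambda\}\setminus D}.$$
Frame indifference and Taylor's formula give (b). Since $|S|\le d$ and $M=\varepsilon^{-o(1)}$,
$$\|e-S(\beta)/\varepsilon\|_{L^1}+\varepsilon^{-1}\|\beta-\beta'\|_{L^1}\le C\varepsilon\Lambda M\to0 .$$

We have $\min(d^2,d^{3/2})(\beta')\,dx\le C\varepsilon^2\sigma$. By (T2) and the inequalities of Hölder and Young, for $s\ge\varepsilon$ and $B_{2s}(x)\subset\Omega$ there is a rotation $R_{x,s}$ with
$$\|\beta'-R_{x,s}\|_{L^{3/2}(B_s(x))}\le C\varepsilon\big(s+\sigma(B_{2s}(x))\big).\tag{4}$$
Likewise, on each $\lambda\Omega$ with $\frac12<\lambda<1$, the field $\beta'$ is within $C\varepsilon M$ of a rotation in $L^{3/2}$.

Let $R$ be the rotation in the polar decomposition of $\int\phi_0\beta'$, and let $\xi=(R^T\beta'-I)/\varepsilon$. Then (a) holds and $\|\xi\|_{L^{3/2}(\lambda\Omega)}\le CM$. We claim that
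$$|e-\operatorname{sym}\xi|\le C(\varepsilon\Lambda)^{1/2}|\xi|^{3/2}+\varepsilon^{-1}1_D.\tag{5}$$
Where $\varepsilon|\xi|\le1/\Lambda$, the left side is at most $C\varepsilon|\xi|^2$ off $D$ and at most $1/\varepsilon$ on $D$. Elsewhere it is at most $2|\xi|$. This proves (5), and (c) follows.

For (d), estimate (4) gives $|R_{x,s}-R_{x,2s}|\le C\varepsilon K/s$. For $s$ comparable to $s_V$ we have $|R_{x,s}-R|\le C_V\varepsilon K$. Summing over dyadic scales gives $|R_{x,s}-R|\le C_V\varepsilon K/s$, so $\|\xi\|_{L^{3/2}(B_s(x))}\le C_VKs$. Now integrate (5), using $|D\cap B_s(x)|\le\varepsilon^2Ks$. ∎

## 4. The energy at one scale

Fix a radial $\chi\in C_c^\infty(B_1)$ with $\int\chi=0$. Normalize it so that $\int_0^\infty|\hat\chi(\rho k)|^2\,d\rho/\rho=1$ for $k\neq0$, where $\hat\chi(k)=\int\chi(x)\exp(-ik\cdot x)\,dx$. Put $\chi_\rho=\rho^{-3}\chi(\cdot/\rho)$. Plancherel's theorem gives
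$$\int_{\mathbb R^3}W_0(e)=\int_0^\infty\mathcal E(e,\rho)\frac{d\rho}\rho,\qquad \mathcal E(e,\rho):=\int_{\mathbb R^3}W_0(\chi_\rho*e).\tag{6}$$

A straight dislocation carries exactly the energy $\psi$ at each scale:
$$\int_{t^\perp}W_0(\chi*\beta_{b,t})\,d\mathcal H^2=\psi(b,t).\tag{7}$$
Indeed, in polar coordinates the unitary Fourier transform of the plane multiplies $r^{-1}\exp(im\varphi)$ by $(-i)^{|m|}$. So it preserves the angular $L^2$ inner product of $(-1)$-homogeneous functions. Plancherel's theorem and the normalization of $\chi$ then give (7).

For an open cube $Q$ of side $s$, let $Q^\delta=\{x\in Q:\operatorname{dist}(x,\partial Q)>\delta s\}$.

**Lemma 5.** *For small $\delta>0$ there are $L\ge1$ and $\theta>0$ with the following property. Let $Q$ have side $s$. Let $[y_-,y_+]$ be the intersection of $\overline Q$ with a line meeting $Q^\delta$, and let $\nu_Q=b[y_-,y_+]$. Suppose that $e\in L^2(\mathbb R^3)$ is symmetric and*
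$$\Big|\int e:\operatorname{curl}\Phi-\langle\nu_Q,\Phi\rangle\Big|\le\theta\,|b|\,s^2\operatorname{Lip}(\Phi)\tag{8}$$
*for all $\Phi\in C_c^\infty(Q;\mathbb R^{3\times3})$ with symmetric curl. Then*
$$\int_QW_0(\chi_{s/L}*e)\ge(1-\delta)\Psi(\nu_Q).$$

*Proof.* By scaling and translation, assume that $s=L$, $|b|=1$ and the line is $\mathbb Rt$. Let $\alpha>0$ be small, and put $\beta^\chi=\chi*\beta_{b,t}$.

The operator $\operatorname{inc}\Theta=\operatorname{curl}((\operatorname{curl}\Theta)^T)$ preserves symmetry. On symmetric divergence-free fields, $\operatorname{inc}\operatorname{inc}=\Delta^2$. The field $\mathbb C\beta^\chi\in L^2(t^\perp)$ is symmetric and divergence-free. Cut off its frequencies smoothly to an annulus, apply $\Delta^{-2}\operatorname{inc}$, and cut off the resulting Schwartz field in space. This gives a symmetric $\Theta\in C_c^\infty(t^\perp)$, regarded as $t$-invariant, with
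$$\|\operatorname{inc}\Theta-\mathbb C\beta^\chi\|_{L^2(t^\perp)}\le\alpha .$$
After rotating $t$ to a fixed axis, the fields $\mathbb C\beta^\chi$ form a compact subset of $L^2(\mathbb R^2)$. So the support and the $C^2$ norm of $\Theta$ can be bounded in terms of $\alpha$ alone.

Let $l=|y_+-y_-|\ge2\delta L$. Let $0\le\zeta\le1$ be a cutoff in the coordinate along the segment. Take it supported at distance at least $\alpha l$ from the endpoints, and equal to one except within $2\alpha l$ of them, with $|\zeta'|+|\zeta''|\le C_{\alpha,\delta}/L$. By convexity, points of the segment in $\operatorname{supp}\zeta$ have distance at least $\alpha\delta L$ from $\partial Q$. For large $L$, therefore,
$$\Sigma=\operatorname{inc}(\zeta\Theta)\qquad\text{and}\qquad\Phi=\chi*(\operatorname{curl}(\zeta\Theta))^T$$
are supported in $Q$. They satisfy
$$\operatorname{curl}\Phi=\chi*\Sigma,\qquad \operatorname{Lip}\Phi\le C_\alpha,\qquad \|\Sigma-\zeta\operatorname{inc}\Theta\|_{L^2}^2\le C_{\alpha,\delta}/L .$$
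Also $\langle\nu_Q,\Phi\rangle=\int\beta_{b,t}:\operatorname{curl}\Phi=\int\beta^\chi:\Sigma$.

Let $W_0^*$ be the convex conjugate of $W_0$ on symmetric matrices. Using (8) and then (7), we get for large $L$
$$\int_QW_0(\chi*e)\ge\int\big[(\chi*e):\Sigma-W_0^*(\Sigma)\big]\ge\int\big[\beta^\chi:\Sigma-W_0^*(\Sigma)\big]-C_\alpha\theta L^2\ge(1-C\alpha)\,l\,\psi(b,t)-C_\alpha\theta L^2 .$$
Choose $\alpha$, then $L$, then $\theta$. ∎

## 5. Proof of the structure theorem

We use the objects of Lemma 4. We prove the last inequality of Theorem 2 in the stronger form
$$\Lambda\,\Psi_{R_\varepsilon}(\nu_\varepsilon^0)\le(1+C\delta)\int_0^\delta\mathcal E(e_\varepsilon,\rho)\frac{d\rho}\rho.\tag{9}$$
This suffices by (6) and Lemma 4(b).

Replace $\mathcal B$ by $R_\varepsilon^T\mathcal B$. Write $\mu$ for $R_\varepsilon^T\mu_\varepsilon'$, and drop the index $\varepsilon$ from $e,\xi,\sigma$. The only quantitative property of the lattice used below is $|b|\ge1$ for $b\neq0$. Fix $\delta$, and take $L,\theta$ from Lemma 5. All $o(\cdot)$ terms refer to $\varepsilon\to0$ and are uniform in the index $j$ below.

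### Step 0. Parameters

By (1) we can choose integers $J=J_\varepsilon$ with
$$J/\log\Lambda\to\infty,\qquad J\le\Lambda^{1/4},\qquad J\log N=o(\Lambda).$$
For $1\le j\le J-1$, put
$$\ell=\Lambda/J,\qquad H=\Lambda^4,\qquad K=MH^{2J},\qquad r_j=\varepsilon^{1-j/J},\qquad \tau_j=H^{2(j-J)} .$$
Then $\log(r_{j+1}/r_j)=\ell$, and for small $\varepsilon$,
$$\log K=o(\ell),\qquad r_j\le\tau_j\le H^{-2},\qquad J\Lambda M=o(HN),\qquad \varepsilon\Lambda K^3=o(r_1).\tag{10}$$
Let
$$V_j=\Big\{x:\operatorname{dist}(x,U)<\tfrac12(1-j/J)\operatorname{dist}(U,\partial\Omega)\Big\}.$$
Every ball of radius at most $10H^{-2}$ that meets $V_{j+1}$ lies in $V_j$.

### Step 1. Almost minimizing networks

Let $\mathcal A_j$ be the class of networks $\nu$ for which $\mu-\nu$ is a finite sum of cycles $T_i$, supported in balls $B_i\subset\Omega$ of radii $\rho_i$, with
$$\sum_i\mathbf M(T_i)\le j\Lambda M,\qquad \sum_{\rho_i>r_j}\rho_i\le\tau_j .\tag{11}$$
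So we may change $\mu$ at scales below $r_j$, and also in a few larger balls. The larger balls allow us to discard small dense tangles. By (3) and (10), every $\nu\in\mathcal A_j$ satisfies
$$|\langle\mu-\nu,\Phi\rangle|\le o(N)\operatorname{Lip}\Phi.\tag{12}$$

The numbers $m_j=\inf_{\nu\in\mathcal A_j}|\nu|(V_j)$ are nonincreasing and at most $M$. Hence
$$\sum_j\log\frac{m_j+N}{m_{j+1}+N}\le C\log\Lambda .$$
Let $\omega=(\log\Lambda/J)^{1/2}$, which tends to zero. Call $j\le J-2$ *good* if $m_j-m_{j+1}\le\omega(m_j+N)$. All but $o(J)$ indices are good.

For each good $j$, choose $\nu\in\mathcal A_j$ with $|\nu|(V_j)\le m_j+\omega N$, together with a decomposition (11). Put $m=|\nu|(V_j)+N$, so that $N\le m\le3M$. Then
$$|\nu'|(V_{j+1})\ge|\nu|(V_j)-2\omega m\qquad\text{for all }\nu'\in\mathcal A_{j+1}.\tag{13}$$
Taking $\nu'=\nu$ gives $|\nu|(V_j\setminus V_{j+1})=o(m)$. We measure all errors relative to $m$, and prove $m\le CN$ only at the end.

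For a ball $B\subset V_j$ of radius $\rho_B$, define
$$n(B)=\mathbf M(\partial(\nu\llcorner B)),\qquad \operatorname{def}(B)=\big(|\nu|(B)-\rho_Bn(B)\big)_+ .$$
Consider disjoint balls in $V_j$ whose radii either are all at most $r_{j+1}$ or have sum at most $\tau_{j+1}/2$. We claim that
$$\sum_B\operatorname{def}(B)\le2\omega m.\tag{14}$$
It suffices to treat finitely many balls with positive deficit. In each, replace $\nu\llcorner B$ by the cone from the centre over $\partial(\nu\llcorner B)$, which has mass at most $\rho_Bn(B)$. This subtracts cycles of total mass at most $2m\le\Lambda M$. So the new network belongs to $\mathcal A_{j+1}$, and (13) gives (14).

### Step 2. Good points

*A subset of $V_{j+1}$ covered by balls whose radii sum to at most $2H\tau_j$ has $|\nu|$-measure $o(m)$.*

It suffices to treat finitely many balls meeting $V_{j+1}$. We use the ball growth of Jerrard and Sandier [Je, Sa]. Whenever two balls meet, replace them by a ball containing both, with radius at most the sum of their radii. Between mergers, dilate each ball about its centre with $d\rho_B/du=\rho_B$.

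For $0\le u\le\frac12\log H$ we obtain disjoint families whose radii sum to at most $2H^{3/2}\tau_j\le\tau_{j+1}/2$. The function $u\mapsto\sum_B|\nu|(B)$ is nondecreasing and at most $m$. By (T1), its derivative is at least $\sum_B\rho_Bn(B)$ almost everywhere. So $\sum_B\rho_Bn(B)\le2m/\log H$ for some $u$. By (14), these balls have total measure $o(m)$, which proves the statement.

Put $f_x(s)=|\nu|(B_s(x)\cap V_j)$. Let $G$ be the set of $x\in V_{j+1}$ such that:

* **(G1)** $\sigma(B_s(x))+f_x(s)\le Ks$ for all $s>0$;
* **(G2)** $x$ lies in none of the concentric dilates $HB_i$ with $\rho_i>r_j$;
* **(G3)** $f_x(r_j)\ge r_j/2$.

By the $5r$-covering lemma, the points violating (G1) are covered by balls whose radii sum to at most $20M/K\le\tau_j$. The balls in (G2) have radii summing to at most $H\tau_j$. So the statement above applies to both.

If (G3) fails, then $n(B_s(x))<1$ for some $s\in(r_j/2,r_j)$. By integrality $n(B_s(x))=0$, so $\operatorname{def}(B_s(x))=f_x(s)$. Besicovitch's covering theorem and (14) show that such points have measure at most $C\omega m$. Altogether,
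$$|\nu|(V_j\setminus G)=o(m).\tag{15}$$

### Step 3. Flatness at most scales

Let $t(y)$ be the tangent of $\nu$ at $y$. Put
$$\Gamma_y=y+\mathbb Rt(y),\qquad q(x,y)=1-\frac{|t(y)\cdot(y-x)|}{|y-x|}.$$
Then $\operatorname{dist}^2(x,\Gamma_y)\le2|x-y|^2q(x,y)$.

Fix $x\in G$. By (T1), on $(r_j,r_{j+1}]$ the measure $df_x$ is the sum of $n(B_s(x))\,ds$ and the image of $q(x,\cdot)|\nu|$ under $y\mapsto|y-x|$. Since $f_x$ is nondecreasing and right-continuous, $d\log f_x\ge df_x/f_x$. Also $s\,n(B_s(x))\ge f_x(s)-\operatorname{def}(B_s(x))$. Integrating, and using (G1) and (G3), we obtain the monotonicity inequality
$$\int_{r_j<|y-x|\le r_{j+1}}\frac{q(x,y)}{f_x(|y-x|)}\,d|\nu|(y)\le\log(2K)+\int_{r_j}^{r_{j+1}}\frac{\operatorname{def}(B_s(x))}{f_x(s)}\frac{ds}s.\tag{16}$$

The ratio in the last integral is at most one. For fixed $s$, Besicovitch's theorem and (14) show that it exceeds $\sqrt\omega$ only on a set of $x$ of measure at most $C\sqrt\omega\,m$. Since $\log K=o(\ell)$, the $|\nu|$-integral of the right side of (16) over $G$ is $o(\ell m)$.

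Define $h_s=2$ on $V_j\setminus G$, and for $x\in G$ let
$$h_s(x)=\frac1{s\,f_x(2s)}\int_{B_{2s}(x)}\operatorname{dist}(x,\Gamma_y)\,d|\nu|(y).$$
For $x\in G$, Jensen's inequality gives
$$h_s(x)^2\le\frac{r_j^2}{s^2}+\int_{r_j<|y-x|\le2s}\frac{2|y-x|^2}{s^2}\,\frac{q(x,y)}{f_x(|y-x|)}\,d|\nu|(y).$$
Integrate with respect to $ds/s$ and then in $x$. By (15) and (16),
$$\int_{r_j}^{r_{j+1}/2}\int_{V_j}h_s^2\,d|\nu|\,\frac{ds}s=o(\ell m).$$
So there is $\omega'\to0$ such that
$$\int_{V_j}h_s\,d|\nu|\le\omega'm\tag{17}$$
for all $s\in[Hr_j,r_{j+1}/2]$ outside a set of $ds/s$-measure $o(\ell)$.

Taken over all good $j$, these scales have $ds/s$-measure $(1-o(1))\Lambda$. All of them are smaller than $\delta$. We can therefore fix a good $j$ and a scale $s\in[Hr_j,r_{j+1}/2]$ satisfying both (17) and
$$\mathcal E(e,s/L)\le\frac{1+o(1)}\Lambda\int_0^\delta\mathcal E(e,\rho)\frac{d\rho}\rho\le CN.\tag{18}$$

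### Step 4. Straightening

Take a randomly translated grid of cubes of side $s$, as in [ABO]. By (T1), (17) and Markov's inequality, some translation satisfies
$$|\nu|\Big(V_j\setminus\bigcup Q^\delta\Big)\le C\delta m,\qquad s\sum_{\overline Q\subset V_j}\int(h_s+\omega')\,d|\partial(\nu\llcorner Q)|\le C\omega'm.\tag{19}$$
Let $\mathcal Q$ be the family of cubes that meet $G$ and satisfy $|\nu|(Q^\delta)\ge\delta|\nu|(6Q)$. By (15), (19) and the bounded overlap of the cubes $6Q$,
$$|\nu|\Big(V_j\setminus\bigcup_{\mathcal Q}Q\Big)\le C\delta m.\tag{20}$$

Let $Q\in\mathcal Q$ and $x\in\overline Q$. Then $Q^\delta\subset B_{2s}(x)\subset6Q$. So the $|\nu|$-average of $\operatorname{dist}(x,\Gamma_y)$ over $y\in Q^\delta$ is at most $s\,h_s(x)/\delta$. By (17) and (19), we can choose $y_Q\in Q^\delta$ such that, with $\Gamma_Q=\Gamma_{y_Q}$, the numbers
$$\phi_Q=\frac1s\int_Q\operatorname{dist}(\cdot,\Gamma_Q)\,d|\nu|+\int\operatorname{dist}(\cdot,\Gamma_Q)\,d|\partial(\nu\llcorner Q)|$$
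satisfy $\sum_{\mathcal Q}\phi_Q=o(m)$.

Write $\Gamma_Q\cap\overline Q=[y_-,y_+]$. For $x\in\partial Q$,
$$\min_\pm|x-y_\pm|\le3\delta^{-1}\operatorname{dist}(x,\Gamma_Q).\tag{21}$$
To see this, compare the values at $x$ and at its projection onto $\Gamma_Q$ of the gauge function of $Q$ centred at $y_Q$. This function is $(\delta s)^{-1}$-Lipschitz.

Write $\partial(\nu\llcorner Q)=\sum_kb_k\delta_{x_k}$. Let $z_k$ be the nearer of $y_\pm$ to $x_k$, and set
$$b_Q=\sum_{z_k=y_+}b_k\in\mathcal B,\qquad \nu_Q=b_Q[y_-,y_+],\qquad c_Q=\sum_kb_k[z_k,x_k].$$
Then $T_Q=\nu\llcorner Q-\nu_Q-c_Q$ is a cycle supported in $\overline Q$. By (21), $\mathbf M(c_Q)\le3\phi_Q/\delta$. By (19), $\sum s|b_Q|\le Cm$. Hence $\sum\mathbf M(T_Q)\le Cm\le\Lambda M$. Together with (20), this gives
$$\nu':=\nu-\sum_{\mathcal Q}T_Q\in\mathcal A_{j+1},\qquad \Big|\nu'-\sum_{\mathcal Q}\nu_Q\Big|(V_j)\le C\delta m.\tag{22}$$

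### Step 5. The elastic energy detects the segments

Let $Q\in\mathcal Q$, and let $\Phi\in C_c^\infty(Q)$ have symmetric curl and $\operatorname{Lip}\Phi\le1$. We make three comparisons.

*From $\nu_Q$ to $\nu$.* Use coordinates $(x',z)$ in which $\Gamma_Q$ is the third axis, with direction $t$. Put
$$u(x',z)=\int_0^z\Phi(0,z')\,t\,dz'+\Phi(0,z)\,(x',0)^T.$$
Then $|\nabla u-\Phi|\le2|x'|$, and $|\nabla u|\le Cs$ on $\overline Q$. Since $\langle T_Q,\nabla u\rangle=0$,
$$|\langle\nu-\nu_Q,\Phi\rangle|=|\langle\nu\llcorner Q,\Phi-\nabla u\rangle+\langle c_Q,\nabla u\rangle|\le C_\delta\,s\,\phi_Q .$$

*From $\nu$ to $\operatorname{curl}\xi$.* By (3),
$$|\langle\mu*\eta_\varepsilon-\nu,\Phi\rangle|\le\varepsilon|\mu|(2Q)+\sum_{B_i\cap Q\ne\emptyset}\rho_i\mathbf M(T_i)=:s\,\phi_Q' .$$
Every $B_i$ meeting $Q$ has $\rho_i\le2s/H$. If $\rho_i\le r_j$, this follows from $s\ge Hr_j$. Otherwise it follows from (G2) at a point of $G\cap Q$. Such a ball meets at most eight cubes. Thus (10) and (11) give $\sum_{\mathcal Q}\phi'_Q\le CJ\Lambda M/H=o(m)$.

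*From $\xi$ to $e$.* Since $\operatorname{curl}\Phi$ is symmetric, $\langle\mu*\eta_\varepsilon,\Phi\rangle=\int\operatorname{sym}\xi:\operatorname{curl}\Phi$. By (G1), Lemma 4(d) and (10), we have $\|e-\operatorname{sym}\xi\|_{L^1(Q)}=o(s^2)$, uniformly in $Q$.

Combining the three comparisons,
$$\Big|\int e:\operatorname{curl}\Phi-\langle\nu_Q,\Phi\rangle\Big|\le s\,(C_\delta\phi_Q+\phi_Q')+o(s^2).$$

Let $\mathcal Q'$ consist of the cubes in $\mathcal Q$ with $b_Q\ne0$ and $C_\delta\phi_Q+\phi'_Q\le\frac12\theta s|b_Q|$. Since $|b_Q|\ge1$, these cubes satisfy (8). The remaining cubes have $\sum s|b_Q|=o(m)$. Put $\nu^0=\sum_{\mathcal Q'}\nu_Q$. Lemma 5 and (22) give
$$(1-\delta)\Psi(\nu^0)\le\mathcal E(e,s/L),\qquad |\nu'-\nu^0|(V_j)\le C\delta m.\tag{23}$$

By (18), this proves (9). It also gives $\mathbf M(\nu^0)\le C\Psi(\nu^0)\le CN$. Now apply (13) to $\nu'$:
$$m-N-2\omega m\le|\nu'|(V_{j+1})\le CN+C\delta m .$$
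For small $\delta$, it follows that $m\le CN$. Theorem 2 now follows from (23), (12) and Lemma 4(c), with $\nu_\varepsilon=R_\varepsilon\nu'$ and $\nu_\varepsilon^0=R_\varepsilon\nu^0$. ∎

## 6. Compactness and the lower bound

**Proof of Theorem 1(1).** Use Lemma 4. Along a subsequence, $R_\varepsilon\to R$ and $e_\varepsilon/a\rightharpoonup e$ in $L^2$.

Apply Theorem 2 on $U=\lambda\Omega$ with $\lambda<1$. It gives $|\nu_\varepsilon|(U)\le CN$, with $C$ independent of $\lambda$. By a diagonal argument, $\mu_\varepsilon/N\to\mu$ in $\mathcal D'(\Omega)$, where $\mu$ is a finite divergence-free measure. If $N=1$, the closure theorem shows that $\mu$ is a network.

By Lemma 4(a) and (c),
$$\frac{\operatorname{sym}\xi_\varepsilon}{\bar a}\to\Big(\lim\frac a{\bar a}\Big)e,\qquad \frac{\operatorname{curl}\xi_\varepsilon}{\bar a}\to\Big(\lim\frac N{\bar a}\Big)R^T\mu .$$
The gradient of a skew field is a fixed linear function of its curl. So $\nabla\operatorname{skew}\xi_\varepsilon/\bar a$ converges in $\mathcal D'$. Every test function is a multiple of $\phi_0$ plus the divergence of a test field, and $\int\phi_0\operatorname{skew}\xi_\varepsilon=0$. Hence $\xi_\varepsilon/\bar a$ converges in $\mathcal D'$ to some $\xi$, which satisfies the constraints in the table.

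The linear form of (T2), applied to mollifications of $\xi$ on $\lambda\Omega$ with $\lambda\uparrow1$, gives $\xi\in L^{3/2}(\Omega)$. Lemma 4(c) gives (2). ∎

**Proof of Theorem 1(2).** We may assume that the lower limit is a finite limit, and pass to the subsequence just constructed. Testing (2) with $\phi_0$ shows that two choices of $R_\varepsilon$ differ by $O(\varepsilon\bar a)$. So the given limit agrees with the one above, up to a constant skew matrix in $\xi$. In particular it is a state.

Split the integral (6) at $\rho=\delta$. Use weak lower semicontinuity and Fatou's lemma for $\rho>\delta$, and (9) for $\rho<\delta$. With Lemma 4(b), this gives
$$\liminf\frac{E_\varepsilon}{N\Lambda}\ge\int_\delta^\infty\mathcal E(e,\rho)\frac{d\rho}\rho+\frac1{1+C\delta}\liminf\frac{\Psi_R(\nu_\varepsilon^0)}N .$$
Here we used $\Psi_{R_\varepsilon}=(1+o(1))\Psi_R$, which follows from (T3).

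Subadditivity gives $\Psi_R(\nu_\varepsilon^0)\ge\mathcal G_R(\nu_\varepsilon,U)-C\delta N$. By (T4), the same holds with $\Psi_R^{\rm rel}$ in place of $\mathcal G_R$. We have $\nu_\varepsilon/N\overset*\rightharpoonup\mu$ in $U=\lambda\Omega$. Use the lower semicontinuity of $\mathcal G_R$, or that of $\Psi_R^{\rm rel}$ if $N=1$. Finally let $\delta\to0$ and $\lambda\uparrow1$. ∎

## 7. The upper bound

Rotating the lattice and $\beta$, we may assume $R=I$. We obtain the convergences (2) in the norm of $H^{-2}(\Omega)$, so diagonal arguments are allowed. A *polygon* is a cycle that is a finite sum of segments with Burgers vectors in $\mathcal B$.

### 7.1 Dislocation densities as superpositions of lines

The next lemma is essentially contained in [CGMas] and [FG]. We give a short proof of the form we need.

**Lemma 6.** *(a) For every network $\mu$ there are polygons $\nu_n\overset*\rightharpoonup\mu$ in $\Omega$ with $\limsup\Psi(\nu_n,\overline\Omega)\le\Psi^{\rm rel}(\mu,\Omega)$.*

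*(b) For every divergence-free $\mu\in C_c^\infty(\mathbb R^3)$ there are polygons $\nu_n$ in a fixed ball such that $\nu_n/n\overset*\rightharpoonup\mu$ and $\limsup\frac1n\Psi(\nu_n,A)\le\mathcal G(\mu,A)$ for all compact $A$.*

*Proof.* For a finite sum of segments $\nu$, let $\Delta(\nu)=\sup\{\langle\partial\nu,u\rangle:\operatorname{Lip}u\le1\}$. Apply the duality formula for minimal connections [BCL] to each lattice coordinate. It shows that $\nu$ can be closed by adding segments of total length at most $C\Delta(\nu)$, each carrying a basis vector of $\mathcal B$. Bend these slightly to avoid overlaps. Thus closing $\nu$ adds at most $C\Delta(\nu)$ to its mass and to $\Psi$.

(a) By the definition of the envelope, it suffices to obtain the bound $\Psi(\mu,\Omega)$ when this is finite. Extend $\mu$ by (T4). By rectifiability, $\mu$ differs by mass at most $\alpha$ from a finite sum of disjoint compact $C^1$ arcs with constant Burgers vectors. The arcs can be chosen to avoid $\partial\Omega$ and to have energy at most $\Psi(\mu,\Omega)+\alpha$ in $\Omega$. Replace them by fine inscribed polygonal arcs. The result has $\Delta\le C\alpha$. Close it and let $\alpha\to0$.

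(b) Approximate $\mu$ within $\alpha$ in $L^1$ by a finite sum $\mu'=\sum\lambda_k\,b_k\otimes t_k\,1_{Q_k}$ over cubes, with
$$\sum\lambda_k|Q_k|\psi(b_k,t_k)\le\mathcal G(\mu,\mathbb R^3)+\alpha.$$
Replace the $k$-th term by the part in $Q_k$ of a square array of lines, with direction $t_k$, Burgers vector $b_k$ and $n\lambda_k$ lines per unit area. Translate the arrays to avoid overlaps.

The resulting sum $\nu_n'$ satisfies $\nu_n'/n\overset*\rightharpoonup\mu'$ and $\mathbf M(\partial\nu_n')=O(n)$. The Arzelà–Ascoli theorem and $\partial\mu=0$ give $\limsup\Delta(\nu_n')/n\le C\alpha$. Close $\nu'_n$ and take a diagonal sequence as $\alpha\to0$. This proves the bound with $\mathbb R^3$ in place of $A$. The bound for $A$ follows from $\Psi\ge\mathcal G$ and the lower semicontinuity of $\mathcal G$ on $\mathbb R^3\setminus A$. ∎

Write $d_\nu(x)=\operatorname{dist}(x,\operatorname{supp}\nu)$.

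**Lemma 7.** *Let $\mu\in C_c^\infty(\mathbb R^3)$ be divergence-free and let $\delta>0$. There is a finite positive measure $P$, carried by translates of one polygon and by straight lines with Burgers vectors in a finite subset of $\mathcal B$, such that*
$$\int\nu\,dP=\mu\ \text{ near }\overline\Omega,\qquad \int\Psi(\nu,\overline\Omega)\,dP\le\mathcal G(\mu,\Omega)+\delta,\qquad P\{\nu:d_\nu(x)<r\}\le C_Pr^2$$
*for all $x$ and $r$.*

*Proof.* Let $\varphi$ be a mollifier with small support. Then take $n$ large in Lemma 6(b). Let $P_1$ be $1/n$ times the law of $\nu_n$ translated by a random vector with density $\varphi$. We can arrange that $\int\Psi(\nu,\overline\Omega)\,dP_1\le\mathcal G(\mu,\Omega)+\delta/2$, and that $\mu'=\mu-\frac1n\nu_n*\varphi$ is arbitrarily small in $C^2$.

Expand $\mu'$ in a real Fourier series on a fixed large cube. The norms of its coefficients sum to at most $C\|\mu'\|_{C^2}$. A coefficient $A$ of frequency $k$ satisfies $Ak=0$. So $A=\sum_{i=1}^3b_i\otimes v_i$, where $(b_i)$ is a fixed basis of $\mathcal B$ and $v_i\perp k$. Splitting sines and cosines into positive and negative parts gives
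$$\mu'=\sum_lf_l\,b_l\otimes t_l,\qquad f_l\ge0,\qquad \partial_{t_l}f_l=0,\qquad \sum_l\|f_l\|_\infty\le C\|\mu'\|_{C^2},$$
with each $b_l$ a basis vector.

The $l$-th term is the superposition of the lines $y+\mathbb Rt_l$, $y\in t_l^\perp$, with weight $f_l(y)\,dy$. Keep the lines that meet a fixed ball containing a neighbourhood of $\overline\Omega$, and add their weights to $P_1$. The first two properties follow. The third holds because the translations have bounded density and $\sum\|f_l\|_\infty<\infty$. ∎

### 7.2 Elementary estimates

For a polygon or line $\nu$, write $\beta_\nu*\eta_\varepsilon=u_\nu+v_\nu$, where $u_\nu$ is the part on $\{d_\nu>2\varepsilon\}$. By (T3), $|\beta_\nu|\le C/d_\nu$. In (B) and (C) we also have $|\beta_\nu*\eta_\varepsilon|\le C/\varepsilon$. Thus, uniformly on the family carrying $P$,
$$|u_\nu|\le\frac C{d_\nu},\qquad \int_\Omega|v_\nu|\le C\varepsilon,\qquad \int_\Omega|v_\nu|^p\le C\varepsilon^{2-p}.\tag{24}$$
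Moreover,
$$\limsup_{\varepsilon\to0}\frac1\Lambda\int_\Omega W_0(u_\nu)\le\Psi(\nu,\overline\Omega).\tag{25}$$
Indeed, balls of radius $\alpha$ around the vertices contribute at most $C\alpha$ to the left side. Along the rest of each segment, the kernel formula shows that $u_\nu$ differs from the corresponding translate of $\beta_{b,t}$ by at most $C_\alpha+C\varepsilon/d_\nu^2$ on $\{d_\nu>2\varepsilon\}$. Integrate in cylindrical coordinates and let $\alpha\to0$.

For every $\alpha>0$ and all matrices $A,B$,
$$W(I+A+B)\le(1+\alpha)W_0(A)+C_\alpha(|A|^4+|B|^p),\tag{26}$$
$$|S(I+A+B)-\operatorname{sym}A|\le C(|A|^2+|B|).\tag{27}$$
For small $A,B$, (27) is Taylor's formula, and (26) follows from it and $W(F)=W(I+S(F))$. Otherwise they follow from $W(F)\le C|F-I|^p$ and $|S(F)|\le|F-I|$.

### 7.3 Proof of Theorem 1(3)

**The case $N\to\infty$.** Replace $(\mu,e,\xi)$ by $(\lambda^{-1}\mu,e,\xi)(\cdot/\lambda)$ with $\lambda\downarrow1$, and mollify. This preserves the constraints and does not increase the energy in the limit. So we may assume that the data are smooth on a larger star-shaped set.

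By Poincaré's lemma, $\mu=\operatorname{curl}\Xi$ there. Cutting off away from $\overline\Omega$, we may take $\Xi,e,\xi\in C_c^\infty(\mathbb R^3)$. Apply Lemma 7 to $\operatorname{curl}\Xi$ and to $\operatorname{curl}e$, obtaining measures $P$ and $P'$. Define a smooth field $Z_0$ and an intensity $P_\varepsilon$ as follows.

| Regime | $Z_0$ | $P_\varepsilon$ |
|---|---|---|
| $1\ll N\ll\Lambda$ | $a\xi+N\Xi$ | $NP$ |
| $N=\Lambda$ | $N\xi$ | $NP$ |
| $N\gg\Lambda$ | $N\xi+ae$ | $NP+aP'$ |

In each case $\operatorname{curl}Z_0=\int\nu\,dP_\varepsilon$ near $\overline\Omega$. The field $Z=Z_0*\eta_\varepsilon$ satisfies $\operatorname{sym}Z/a\to e$ and $Z/\bar a\to\xi$, uniformly on $\Omega$.

Let $\Pi$ be a Poisson process with intensity $P_\varepsilon$. Put
$$\mu_\varepsilon=\sum_{\nu\in\Pi}\nu,\qquad X=\sum_{\nu\in\Pi}u_\nu-\int u_\nu\,dP_\varepsilon,\qquad Y=\sum_{\nu\in\Pi}v_\nu-\int v_\nu\,dP_\varepsilon,$$
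and let $\beta_\varepsilon=I+\varepsilon(Z+X+Y)$. Then $\operatorname{curl}\beta_\varepsilon=\varepsilon\,\mu_\varepsilon*\eta_\varepsilon$ in $\Omega$.

A centred Poisson sum $I_f=\sum_{\Pi}f-\int f\,dP_\varepsilon$ of a real function $f$ satisfies
$$\mathbb EI_f^2=\int f^2dP_\varepsilon,\qquad \mathbb EI_f^4=\int f^4dP_\varepsilon+3\Big(\int f^2dP_\varepsilon\Big)^2,\qquad \mathbb E|I_f|^p\le2\int|f|^pdP_\varepsilon .$$
The last bound follows by interpolation between $p=1$ and $p=2$.

The first identity, (25) and the reverse Fatou lemma give
$$\limsup\frac1{N\Lambda}\,\mathbb E\int_\Omega W_0(X)\le\mathcal G(\mu,\Omega)+\delta .$$
In the last regime, $P'$ does not contribute here because $a=o(N)$.

By (24) and the last property in Lemma 7, $\mathbb E|X(x)|^4\le C(N\varepsilon^{-2}+N^2\Lambda^2)$. Therefore
$$\mathbb E\Big[\varepsilon^2\int_\Omega|Z+X|^4+\varepsilon^{p-2}\int_\Omega|Y|^p+|\mu_\varepsilon|(\Omega)\Big]\le CN .$$
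Apply (26) with $A=\varepsilon(Z+X)$ and $B=\varepsilon Y$. Since $\mathbb EX=0$, the cross term between $Z$ and $X$ has zero expectation. Letting $\alpha\to0$ after $\varepsilon\to0$, we obtain
$$\limsup\frac{\mathbb E\,E_\varepsilon(\mu_\varepsilon,\beta_\varepsilon)}{N\Lambda}\le\int_\Omega W_0(e)+\mathcal G(\mu,\Omega)+\delta.\tag{28}$$

Finite measures embed continuously in $H^{-2}(\Omega)$. So the variance identity and (24) give
$$\mathbb E\|\mu_\varepsilon-\mathbb E\mu_\varepsilon\|^2_{H^{-2}}+\mathbb E\|X\|_{H^{-2}}^2\le CN,\qquad \mathbb E\int_\Omega\big(|Y|+\varepsilon|Z+X|^2\big)\to0 .$$
Together with (27), this shows that (2) holds in $H^{-2}$ in probability, with $R_\varepsilon=I$.

Thus there are events of probability tending to one on which the errors in (2) tend to zero uniformly. In each such event, choose a realization whose energy is at most $1+o(1)$ times the expected energy. This is possible because the energy is nonnegative. Use (28) and let $\delta\to0$.

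**The case $N=1$.** Smooth $\xi$ as above. By Lemma 6(a), it suffices to treat a polygon $\nu$ and to reach the energy $\int_\Omega W_0(e)+\Psi(\nu,\overline\Omega)$. Take
$$\mu_\varepsilon=\nu,\qquad \beta_\varepsilon=I+\varepsilon(a\,\xi*\eta_\varepsilon+u_\nu+v_\nu).$$
Since $u_\nu$ is bounded in $L^1(\Omega)$, the cross term in the quadratic energy is $O(a)=o(\Lambda)$. Estimates (24)–(27) give both the convergence and the energy bound.

In all cases $\limsup E_\varepsilon/(N\Lambda)\le F$. The lower bound turns this into convergence. ∎
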